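\documentclass[a4paper,12pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{\indent\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\indent\sc Lemma}
\newtheorem{corollary}[theorem]{\indent\sc Corollary}
\newtheorem{proposition}[theorem]{\indent\sc Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{\indent\sc Definition}
\numberwithin{equation}{section}

\newcommand{\ve}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\delbar}{\overline{\partial}}
\newcommand{\wM}{\widetilde{M}}

\begin{document}

\title[Coverings of K\"ahler hyperbolic manifolds]
{Universal coverings of K\"ahler hyperbolic manifolds are Stein}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 32Q30; Secondary 32E10, 32U05, 32W20}
\keywords{K\"ahler hyperbolic manifolds; Shafarevich conjecture; hyperconvexity;
Demailly--Nemirovski--Fu--Shaw type functions; Monge--Amp\`ere equations.}

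\begin{abstract}
We prove that the universal covering of a compact K\"ahler hyperbolic manifold, in the sense of Gromov, is Stein and has a bounded strictly plurisubharmonic exhaustion function.
This answers the question of Shafarevich for these manifolds, and in particular for aspherical compact K\"ahler manifolds with word hyperbolic fundamental group.
More generally, a K\"ahler manifold of bounded geometry is tamed uniformly by the differential of a bounded $1$-form if and only if it has a uniformly strictly plurisubharmonic exhaustion function with bounded derivatives.
The proof compares Monge--Amp\`ere integrals of consecutive degrees over the level sets of an auxiliary function.
It needs no pseudoconvexity, no sign of the curvature, and no linear representation of the fundamental group.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a connected compact K\"ahler manifold of complex dimension $n\geq 1$ and $\wM$ be its universal covering.
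This paper is concerned with holomorphic and plurisubharmonic functions on $\wM$ when $M$ is \emph{K\"ahler hyperbolic} in the sense of Gromov \cite{G}, that is, when some K\"ahler form of $M$ lifts to the differential of a bounded $1$-form on $\wM$.

The guiding question goes back to Shafarevich, who asked whether the universal covering of a projective manifold is holomorphically convex (see \cite{Kol}).
When $\wM$ has no compact analytic subset of positive dimension, the question is whether $\wM$ is Stein.
The answer is affirmative when $M$ has non-positive sectional curvature (see \cite{GW}), and when $M$ is projective with linear fundamental group \cite{E, EKPR}; see \cite{CCE} for the K\"ahler case.
In these results the plurisubharmonic functions come from a distance function or from equivariant harmonic maps.
For arbitrary fundamental groups, Napier \cite{Na} obtained convexity with respect to sections of positive line bundles, which does not produce functions.
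Some hypothesis is in fact needed: the recent preprint \cite{OAI} constructs a projective fourfold whose universal covering has no compact analytic subset of positive dimension and is not Stein.

K\"ahler hyperbolicity is a natural hypothesis to test, since it depends only on the homotopy type of $M$ and on a K\"ahler class.
Gromov \cite{G} showed that it forces $\wM$ to carry square integrable holomorphic $n$-forms and $M$ to be projective.
Moreover the canonical bundle of $M$ is ample \cite{ChY}.
These results again concern sections of a positive line bundle.
To our knowledge, it was not known in general whether $\wM$ has a single non-constant holomorphic function.
Our first main result is the following.

\begin{theorem}\label{thm:main}
Let $M$ be a connected compact K\"ahler hyperbolic manifold.
Then $\wM$ is Stein. Moreover it is hyperconvex: there is a $C^\infty$ strictly plurisubharmonic proper function $\wM\to[-1,0)$.
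The same holds for $\wM/H$ for every amenable subgroup $H\subset\pi_1(M)$.
\end{theorem}

Liu, Maxim and Wang \cite{LMW} conjectured, as a special case of the question of Shafarevich, that every aspherical projective manifold has Stein universal covering.
Theorem \ref{thm:main} settles this for word hyperbolic groups.

\begin{theorem}\label{thm:hyp}
Let $M$ be a connected compact K\"ahler manifold with word hyperbolic fundamental group.
Assume that some K\"ahler class vanishes on the image of $\pi_2(M)\to H_2(M,\mathbb{R})$.
Then $\wM$ is Stein and hyperconvex.
This applies when $M$ is aspherical with word hyperbolic fundamental group, and in particular when $M$ is homotopy equivalent to a closed Riemannian manifold of negative sectional curvature.
\end{theorem}

Our starting point is the method of Koike \cite{Ko}.
Following Demailly \cite{De87}, Nemirovski \cite{N}, and Fu and Shaw \cite{FS}, he attaches to a plurisubharmonic function $\psi$ on the complement of a divisor the integrals
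\[
F_k(s)=\int_{\{\psi=s\}}d^c\psi\wedge(dd^c\psi)^k\wedge\omega^{n-k-1},
\]
which he calls \emph{Demailly--Nemirovski--Fu--Shaw type functions}.
By Stokes' theorem they are governed by a global quantity, in his case an intersection number, and this quantity decides whether the Levi forms of the level sets degenerate.
We use these functions to rule degeneration out.
We form them for the solution of a Monge--Amp\`ere equation on the covering, so that the top one is governed by the prescribed mass.
A bounded primitive of $\omega$ then transmits this control from each degree to the next lower one (\S\ref{subsec:DNFS}).
No group action is involved, and Theorems \ref{thm:main} and \ref{thm:hyp} follow from the next result.
Bounded geometry is defined in \S\ref{subsec:setting}; every covering of a compact K\"ahler manifold has it.

\begin{theorem}\label{thm:general}
Let $(X,\omega)$ be a connected non-compact K\"ahler manifold of dimension $n$ with bounded geometry.
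Then the following conditions are equivalent:\\
$(i)$ There is a bounded measurable real $1$-form $\alpha$ such that $(d\alpha)^{1,1}\geq\omega$ in the sense of currents.\\
$(ii)$ There is $\Lambda>0$ such that
\[
\int_X\chi^2\,\omega\wedge S\leq\Lambda\int_X d\chi\wedge d^c\chi\wedge S
\]
for every smooth closed positive $(n-1,n-1)$-form $S$ and every real-valued $\chi\in C_c^\infty(X)$.\\
$(iii)$ There are $\ve>0$ and a negative plurisubharmonic function $u\in L^{n+1}(X,\omega^n)$ such that $dd^cu\geq\ve|u|\,\omega$.\\
$(iv)$ There is a $C^\infty$ exhaustion function $v$ such that $dd^cv\geq\omega$ and the derivatives of $v$ of each positive order are bounded.\\
If they hold, then $X$ is Stein and hyperconvex.
\end{theorem}

By $(iv)$, the form $dd^cv$ is a complete K\"ahler metric, comparable with $\omega$, whose potential has bounded gradient.
This is the condition of Donnelly and Fefferman \cite{DF}.
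It obviously implies Gromov's condition, and the theorem gives the converse up to a bi-Lipschitz change of the metric.

The main implication is $(ii)\Rightarrow(iii)$.
For $n=1$ it is essentially the classical relation between the bottom of the spectrum and positive supersolutions (see \cite{Su}).
For $n\geq2$ the difficulty is that $(ii)$ concerns \emph{closed} positive forms, whereas the existence of $u$ is dual to a statement on \emph{all} positive forms.
We pass from the former to the latter by a device of Chiose \cite{Ch} and Popovici \cite{P}, which combines a Monge--Amp\`ere equation with the Cauchy--Schwarz inequality, and by a duality argument modelled on that of Lamari \cite{La}.
Those authors work on compact manifolds and obtain K\"ahler currents, which may have logarithmic poles.
Here the estimates of \S\ref{subsec:DNFS} yield the factor $|u|$ in $(iii)$.
Because of this factor, $-\log(-u)$ is uniformly strictly plurisubharmonic and has no such poles, so that it can be smoothed by the gluing method of Demailly \cite{De92} and of B\l ocki and Ko\l odziej \cite{BK}.

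Finally, the holomorphic functions that we obtain have controlled growth.

\begin{theorem}\label{thm:functions}
Let $X$ satisfy the conditions of Theorem \ref{thm:general} and fix $o\in X$.
Then there is $a>0$ with the following property: any $1$-jets at any two distinct points of $X$ are attained by a holomorphic function $f$ such that $e^{-a\,{\rm dist}(o,\cdot)}f$ is bounded.
\end{theorem}

In \S2 we fix the setting and state the known results that we use.
In \S3 we solve the auxiliary equation and estimate its solutions through their level sets.
The main theorems are proved in \S4.
\S5 contains examples, a discussion of the hypothesis, and applications to deformations and to the topology at infinity.

\section{Preliminaries}

\subsection{Notation and conventions}
We use the following notation on a K\"ahler manifold $(X,\omega)$ of dimension $n$.
\begin{itemize}
\item $d^c=\frac{\sqrt{-1}}{2}(\delbar-\del)$, so that $dd^c=\sqrt{-1}\del\delbar$.
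\item For a real $1$-form $\gamma$, we put $Q(\gamma)=\sqrt{-1}\gamma^{1,0}\wedge\gamma^{0,1}\geq0$. Thus $Q(d\chi)=d\chi\wedge d^c\chi$.
\item Positive forms are allowed to be degenerate. A real $(n-1,n-1)$-form $T$ is positive if $Q(\gamma)\wedge T\geq0$ for all $\gamma$.
\item An $(n,n)$-form $\sigma$ is identified with the function $\sigma/\omega^n$ when we take products, the negative part $\sigma^-=\max\{-\sigma,0\}$, or a norm.
\item $\|\cdot\|_p$ is the norm of $L^p(X,\omega^n)$, and $q=(n+1)/n$ is the exponent conjugate to $n+1$.
\end{itemize}

\subsection{Standing assumptions}\label{subsec:setting}

\begin{definition}
A K\"ahler manifold $(X,\omega)$ has \emph{bounded geometry} if there are constants $\lambda\geq1$ and $c_0,c_1,\dots$ with the following property.
Each point $x$ has a neighborhood with a biholomorphism $z_x$ onto the ball of radius $4$ in $\mathbb{C}^n$ such that $z_x(x)=0$, the map $z_x$ changes the lengths of tangent vectors by a factor between $\lambda^{-1}$ and $\lambda$, and the coefficients of $\omega$ in this chart have $C^k$ norm at most $c_k$ for each $k$.
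\end{definition}

Such a manifold is complete and has bounded curvature.
Any covering of a compact K\"ahler manifold has bounded geometry, as one sees by lifting charts.

Throughout \S3 and \S4, $(X,\omega)$ is connected, non-compact, and of bounded geometry.
We fix a maximal set $\{x_i\}$ of points at mutual distances at least $\lambda^{-1}$ and write $z_i=z_{x_i}$.
The sets $\{|z_i|<1\}$ cover $X$.
By volume comparison, the number of these charts that contain a given point is bounded.
Hence there is a partition of unity $\{\theta_i\}$ subordinate to the sets $\{|z_i|<2\}$ with uniformly bounded derivatives.
The function
\[
\varrho=\sum_i\theta_i\cdot{\rm dist}(o,x_i)\geq0,
\]
where $o\in X$ is fixed, is a smooth exhaustion function with $d\varrho$ and $dd^c\varrho$ bounded.

We give a name to condition $(ii)$ of Theorem \ref{thm:general}.
\begin{quote}
{\bf Property $(\ast)$.}
For every smooth closed positive $(n-1,n-1)$-form $S$ and every real-valued $\chi\in C^\infty_c(X)$,
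\[
\int_X\chi^2\,\omega\wedge S\leq\Lambda\int_X d\chi\wedge d^c\chi\wedge S.
\]
\end{quote}
Since $S$ is smooth, the inequality extends by mollification to Lipschitz functions $\chi$ with compact support.

\subsection{An existence theorem from \cite{CY}}
We need the following case of a theorem of Cheng and Yau. It requires no sign of the curvature.

\begin{theorem}[{\cite[Theorem 4.4]{CY}}]\label{thm:CY}
Let $(X,\omega)$ be a K\"ahler manifold of bounded geometry, $\beta>0$, and $f\in C_c^\infty(X)$ be real-valued.
Then there are a bounded $C^\infty$ function $\phi$ and a constant $c\geq1$ such that
\[
(\omega+dd^c\phi)^n=e^{\beta\phi+f}\omega^n,\qquad c^{-1}\omega\leq\omega+dd^c\phi\leq c\,\omega .
\]
\end{theorem}

\subsection{Bounded primitives on coverings}

\begin{lemma}\label{lem:primitives}
Let $M$ be a connected compact K\"ahler manifold, and $\omega$ be the lift to $\wM$ of a K\"ahler form of $M$.\\
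$(i)$ If $\pi_1(M)$ is word hyperbolic and the K\"ahler class vanishes on the image of $\pi_2(M)$, then $\omega$ has a bounded primitive.\\
$(ii)$ If $\omega$ has a bounded primitive and $H\subset\pi_1(M)$ is amenable, then $\omega=d\alpha$ as currents for an $H$-invariant bounded measurable $1$-form $\alpha$.
\end{lemma}

\begin{proof}
Assertion $(i)$ is due to Gromov \cite{G}.
By Hopf's theorem the K\"ahler class comes from $H^2(\pi_1(M),\mathbb{R})$.
Every class in this group is represented by a bounded cocycle \cite{Mi}, and a closed $2$-form with bounded cohomology class has a bounded primitive on the universal covering (see \cite{Ke}).

For $(ii)$, consider the real $1$-forms $\alpha$ with $\|\alpha\|_{\infty}\leq A$ and $d\alpha=\omega$.
For large $A$ they form a non-empty convex set, which is compact in the weak-$*$ topology and invariant under $H$.
By amenability $H$ has a fixed point in it.
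\end{proof}

\section{Preparatory results for the proofs of the main theorems}

\subsection{Pointwise inequalities and a first consequence}

\begin{lemma}\label{lem:linalg}
Let $\omega'$ be a positive definite $(1,1)$-form, $T$ a positive $(n-1,n-1)$-form, and $\gamma,\gamma'$ real $1$-forms. At each point the following hold.\\
$(i)$ $(\gamma\wedge\gamma'\wedge T)^2\leq4\,(Q(\gamma)\wedge T)\,(Q(\gamma')\wedge T)$.\\
$(ii)$ $(\omega\wedge T)\,(\omega'^{\,n})\leq n\,(\omega'\wedge T)\,(\omega\wedge\omega'^{\,n-1})$.\\
$(iii)$ If $\omega'^{\,n}\geq c^n\omega^n$ with $c>0$, then $\omega\wedge\omega'^{\,n-1}\geq c^{n-1}\omega^n$.
\end{lemma}

\begin{proof}
We have $\gamma\wedge\gamma'\wedge T=2\,{\rm Re}\,(\gamma^{1,0}\wedge\gamma'^{\,0,1}\wedge T)$, so $(i)$ is the Cauchy--Schwarz inequality for the semi-positive Hermitian form defined by $T$ on $(1,0)$-forms.

Choose coordinates in which $\omega'=\sum e_j$ and $\omega=\sum a_je_j$ at the point, where $e_j=\sqrt{-1}dz_j\wedge d\overline{z}_j$.
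Write $e_j\wedge T=\tau_j\,\omega'^{\,n}$ with $\tau_j\geq0$.
Since $n\,\omega\wedge\omega'^{\,n-1}=(\sum a_j)\,\omega'^{\,n}$, assertion $(ii)$ reads $\sum a_j\tau_j\leq(\sum\tau_j)(\sum a_j)$.
Assertion $(iii)$ follows from $\frac1n\sum a_j\geq(\prod a_j)^{1/n}$.
\end{proof}

The next lemma is the integration by parts that underlies \cite{G}.

\begin{lemma}\label{lem:hardy}
If $(d\alpha)^{1,1}\geq\omega$ and $Q(\alpha)\leq A\,\omega$ almost everywhere, then {\bf Property $(\ast)$} holds with $\Lambda=16A$.
\end{lemma}

\begin{proof}
Test the inequality $(d\alpha)^{1,1}\geq\omega$ on the positive form $\chi^2S$.
As $dS=0$, Lemma \ref{lem:linalg} $(i)$ gives
\begin{align*}
\int_X\chi^2\omega\wedge S&\leq2\int_X\chi\,\alpha\wedge d\chi\wedge S\\
&\leq4\sqrt{A}\Bigl(\int_X\chi^2\omega\wedge S\Bigr)^{1/2}\Bigl(\int_Xd\chi\wedge d^c\chi\wedge S\Bigr)^{1/2}.\qedhere
\end{align*}
\end{proof}

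\subsection{Monge--Amp\`ere equations with solutions vanishing at infinity}
At this stage $X$ is not known to contain any large pseudoconvex domain, so we cannot use the Dirichlet problem for plurisubharmonic functions.
We allow instead a small negative part $-t\omega$ in the Hessian.

\begin{lemma}\label{lem:MA}
Let $\mu\geq0$ be a smooth $(n,n)$-form with compact support, and let $t>0$.
Then there is a $C^\infty$ function $u\leq0$, tending to $0$ at infinity, such that $\omega_u:=t\omega+dd^cu$ is a K\"ahler form and
\begin{equation}\label{eq:MA}
dd^cu\wedge\omega_u^{n-1}\ \leq\ e^{tu}\mu\ \leq\ \omega_u^n .
\end{equation}
\end{lemma}

\begin{proof}
Apply Theorem \ref{thm:CY} with $\beta=t^2$ and $f=\log(1+t^{-n}\mu/\omega^n)\geq0$, and put $u=t\phi$. Then
\begin{equation}\label{eq:MA0}
\omega_u^n=e^{tu}(t^n\omega^n+\mu).
\end{equation}
The operator
\[
\mathcal{L}h=\int_0^1{\rm tr}_{\omega+s\,dd^c\phi}(dd^ch)\,ds
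\]
is elliptic with bounded coefficients, and the equation for $\phi$ reads $(\mathcal{L}-\beta)\phi=f$.

We use the following maximum principle: if $h$ is smooth and bounded above, and $(\mathcal{L}-\beta)h\geq0$ on $\{h>0\}$, then $h\leq0$.
Indeed, suppose that $\sup h>0$.
For small $\eta>0$, the function $h-\eta\varrho$ attains its maximum at a point where $h\geq\frac12\sup h$.
There $\beta h\leq\mathcal{L}h\leq\eta\sup|\mathcal{L}\varrho|$, which is absurd when $\eta$ is small.

Taking $h=\phi$, we get $\phi\leq0$.
Next choose $a>0$ so small that $\mathcal{L}e^{-a\varrho}\leq\beta e^{-a\varrho}$, and $B>0$ so large that $h=-\phi-Be^{-a\varrho}$ is non-positive on the support of $f$.
The maximum principle applies to this $h$ and gives $\phi\geq-Be^{-a\varrho}$.
Thus $u\leq0$ and $u$ tends to $0$ at infinity.

The second inequality in (\ref{eq:MA}) is clear from (\ref{eq:MA0}).
By Lemma \ref{lem:linalg} $(iii)$ and $u\leq0$,
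\[
t\,\omega\wedge\omega_u^{n-1}\geq t^ne^{(n-1)tu/n}\omega^n\geq t^ne^{tu}\omega^n.
\]
Subtracting this from (\ref{eq:MA0}) gives the first inequality.
\end{proof}

\subsection{Demailly--Nemirovski--Fu--Shaw type functions}\label{subsec:DNFS}
In this subsection we assume {\bf Property $(\ast)$}, and $\mu$, $t$, $u$ are as in Lemma \ref{lem:MA}.
For $0\leq k\leq n-1$, the form
\[
S_k=\omega_u^k\wedge\omega^{n-k-1}
\]
is closed and positive.
The set $\{u\leq s\}$ is compact for $s<0$.
For a regular value $s<0$ we define, in analogy with \cite[\S3.3]{Ko},
\[
F_k(s)=\int_{\{u=s\}}d^cu\wedge S_k,
\]
where the level set is oriented as the boundary of $\{u<s\}$.
Stokes' theorem gives
\begin{equation}\label{eq:stokes}
F_k(s)=\int_{\{u<s\}}dd^cu\wedge S_k .
\end{equation}
By Sard's theorem and the coarea formula,
\begin{equation}\label{eq:coarea}
\int_Xg(u)\,du\wedge d^cu\wedge S_k=\int_{-\infty}^0g(s)F_k(s)\,ds
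\end{equation}
for every locally bounded Borel function $g$ on $(-\infty,0]$ that vanishes near $0$.

\begin{lemma}\label{lem:flux}
Let $\nu\geq0$ be a smooth $(n,n)$-form such that $F_k(s)\leq\int_{\{u<s\}}\nu$ for every regular value $s<0$. Then, for every $p\geq1$,
\[
\int_X|u|^{p+1}\omega\wedge S_k\leq\frac{(p+1)^2}{4p}\,\Lambda\int_X|u|^p\,\nu .
\]
\end{lemma}

\begin{proof}
For $\delta>0$ put $w=\max\{-u-\delta,0\}$.
The function $\chi=w^{(p+1)/2}$ is Lipschitz with compact support.
By {\bf Property $(\ast)$}, (\ref{eq:coarea}), and Fubini's theorem,
\begin{align*}
\int_Xw^{p+1}\omega\wedge S_k
&\leq\frac{(p+1)^2}{4}\Lambda\int_{-\infty}^{-\delta}(-s-\delta)^{p-1}F_k(s)\,ds\\
&\leq\frac{(p+1)^2}{4p}\Lambda\int_Xw^p\,\nu .
\end{align*}
Let $\delta\to0$ and use monotone convergence.
\end{proof}

We now descend from $k=n-1$ to $k=0$. Put
\[
E=\int_X|u|\,e^{tu}\mu<\infty,\qquad I_k=\int_X|u|^{n+1-k}\,\omega\wedge S_k .
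\]
Note that $I_0=\|u\|_{n+1}^{n+1}$.
For bounded potentials on domains, a chain of estimates of a similar shape appears in B\l ocki's paper \cite{Bl}.

\begin{proposition}\label{prop:key}
We have $I_{n-1}\leq\Lambda E$, and $I_k\leq C_1E$ for $0\leq k\leq n-1$, where $C_1$ depends only on $n$ and $\Lambda$.
\end{proposition}

\begin{proof}
By (\ref{eq:stokes}) and (\ref{eq:MA}), Lemma \ref{lem:flux} applies with $k=n-1$, $\nu=e^{tu}\mu$, and $p=1$.
This gives $I_{n-1}\leq\Lambda E$.
For $k\leq n-2$ we have
\[
dd^cu\wedge S_k\leq\omega_u\wedge S_k=\omega\wedge S_{k+1}.
\]
So the lemma applies with $\nu=\omega\wedge S_{k+1}$ and $p=n-k$, and gives $I_k\leq\frac{(p+1)^2}{4p}\Lambda\, I_{k+1}$.
\end{proof}

\begin{corollary}\label{cor:mass}
For every compact set $K\subset X$ and every $B>0$ there is a constant $C(K,B)$, independent of $\mu$ and $t$, such that $\int_K\omega_u^n\leq C(K,B)$ whenever $t\leq1$ and $E\leq B$.
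\end{corollary}

\begin{proof}
We prove by induction on $k$ that $m_k(K)=\int_K\omega_u^k\wedge\omega^{n-k}$ is bounded in this way for every $K$.
The case $k=0$ is trivial.
Let $k\leq n-1$.
Take $\theta\in C_c^\infty(X)$ with $0\leq\theta\leq1$ and $\theta=1$ on $K$, and let $K'$ be its support.
Choose $C_\theta\geq1$ with $dd^c\theta\geq-C_\theta\,\omega$.
Integration by parts and the inequality $|u|\leq1+|u|^{n+1-k}$ give
\begin{align*}
m_{k+1}(K)&\leq t\int_X\theta\,\omega\wedge S_k+\int_Xu\,dd^c\theta\wedge S_k\\
&\leq C_\theta\int_{K'}(1+|u|)\,\omega\wedge S_k
\ \leq\ C_\theta\bigl(2m_k(K')+I_k\bigr).
\end{align*}
Since $I_k\leq C_1B$ by Proposition \ref{prop:key}, the induction proceeds.
\end{proof}

\section{Proofs of the main theorems}

\subsection{A general estimate for positive forms}
The following estimate is the dual form of condition $(iii)$ of Theorem \ref{thm:general}.
We stress that $T$ is not assumed to be closed.

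\begin{theorem}\label{thm:dual}
Assume {\bf Property $(\ast)$} and put $\ve=1/(2n\Lambda)$.
For a smooth positive $(n-1,n-1)$-form $T$ with compact support, write
\[
\sigma(T)=dd^cT+\ve\,\omega\wedge T .
\]
Then for every compact set $K\subset X$ there is a constant $C_K$ such that, for all such $T$,
\[
\int_K\omega\wedge T\leq C_K\,\|\sigma(T)^-\|_q .
\]
\end{theorem}

\begin{proof}
By homogeneity it suffices to bound the left-hand side, independently of $T$, under the assumption $\|\sigma(T)^-\|_q\leq1$.
Fix such a $T$ and put $\mu=\omega\wedge T$.
For $0<t\leq1$ let $u=u_t$ be given by Lemma \ref{lem:MA}, and use the notation of \S\ref{subsec:DNFS}.
The constants implicit in $O(t)$ may depend on $T$.

\emph{Step 1.}
By Proposition \ref{prop:key} and H\"older's inequality,
\[
\|u\|_{n+1}^{n+1}\leq C_1E\leq C_1\|u\|_{n+1}\|\mu\|_q .
\]
As $E$ is finite, $\|u\|_{n+1}$ is finite, and it is bounded independently of $t$.
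Since $\mu$ is smooth with compact support, $\int|u|\mu$ and $\int u^2\mu$ are also bounded independently of $t$.
From $0\leq1-e^{tu}\leq t|u|$ we obtain
\begin{equation}\label{eq:remove}
\int_X|u|\,\mu=E+O(t),\qquad\int_K\mu=\int_Ke^{tu}\mu+O(t).
\end{equation}

\emph{Step 2.}
Here we follow the idea of \cite{Ch, P}, with the weight $|u|$ inserted.
By (\ref{eq:MA}) and Lemma \ref{lem:linalg} $(ii)$, we have pointwise
\[
e^{tu}\mu^2\leq(\omega\wedge T)\,(\omega_u^n)\leq n\,(\omega_u\wedge T)\,(\omega\wedge S_{n-1}).
\]
Multiply by $u^2$, take square roots, and integrate.
The Cauchy--Schwarz inequality and Proposition \ref{prop:key} give
\[
E^2\leq\Bigl(\int_X|u|\,e^{tu/2}\mu\Bigr)^2\leq n\,I_{n-1}\int_X\omega_u\wedge T\leq n\Lambda E\int_X\omega_u\wedge T .
\]
Hence
\begin{equation}\label{eq:CP}
E\leq n\Lambda\int_X\omega_u\wedge T .
\end{equation}

\emph{Step 3.}
Integrating by parts, and using $u\leq0$ and (\ref{eq:remove}), we get
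\begin{align*}
\int_X\omega_u\wedge T&=t\int_X\mu+\int_Xu\,\sigma(T)+\ve\int_X|u|\,\mu\\
&\leq\|u\|_{n+1}\|\sigma(T)^-\|_q+\ve E+O(t)\\
&\leq(C_1E)^{1/(n+1)}+\ve E+O(t).
\end{align*}
We insert this in (\ref{eq:CP}). Since $n\Lambda\ve=1/2$, it follows that
\[
E\leq2n\Lambda\,(C_1E)^{1/(n+1)}+O(t).
\]
When $t$ is so small that the last term is at most $1$, this forces $E\leq B$ for a constant $B$ that depends only on $n$ and $\Lambda$.
For such $t$, (\ref{eq:remove}), (\ref{eq:MA}), and Corollary \ref{cor:mass} give
\[
\int_K\mu\leq\int_K\omega_u^n+O(t)\leq C(K,B)+O(t).
\]
Letting $t\to0$ completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:general}}
The implication $(i)\Rightarrow(ii)$ is Lemma \ref{lem:hardy}, and $(iv)\Rightarrow(i)$ follows by taking $\alpha=d^cv$.

\begin{proof}[Proof of $(ii)\Rightarrow(iii)$]
Fix a compact set $K$ with non-empty interior, and let $\ve$ and $C_K$ be as in Theorem \ref{thm:dual}.
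For $h\in L^q(X,\omega^n)$ define
\[
P(h)=\inf_T\Bigl\{C_K\|(h+\sigma(T))^-\|_q-\int_K\omega\wedge T\Bigr\},
\]
where $T$ runs over the convex cone of smooth positive $(n-1,n-1)$-forms with compact support.
Taking $T=0$ gives $P(h)\leq C_K\|h^-\|_q$.
Theorem \ref{thm:dual} and the inequality $\sigma(T)^-\leq(h+\sigma(T))^-+|h|$ give $P(h)\geq-C_K\|h\|_q$.
Thus $P$ is real-valued.
It is positively homogeneous and subadditive, because $\sigma$ is linear and $(h+h')^-\leq h^-+h'^-$.

By the Hahn--Banach theorem there is a linear functional $\ell\leq P$.
It is continuous, and $\ell(h)\leq0$ for $h\geq0$.
Hence $\ell(h)=\int_Xuh\,\omega^n$ for some $u\in L^{n+1}$ with $u\leq0$.
For each $T$ we have $\ell(-\sigma(T))\leq P(-\sigma(T))\leq-\int_K\omega\wedge T$, that is,
\[
\int_Xu\,(dd^cT+\ve\,\omega\wedge T)\geq\int_K\omega\wedge T .
\]
This means that $dd^cu\geq\ve|u|\,\omega+\mathbf{1}_K\,\omega$ as currents.
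So $u$ agrees almost everywhere with a plurisubharmonic function, which is non-positive and not identically zero.
By the maximum principle it is negative.
\end{proof}

\begin{proof}[Proof of $(iii)\Rightarrow(iv)$]
Let $u$ and $\ve$ be as in $(iii)$, and let $\delta>0$ be small.
In this proof, $C$ denotes constants that are independent of $\delta$, of the chart, and of the point.
Fix a standard mollifier supported in the unit ball of $\mathbb{C}^n$.
On $\{|z_i|\leq2\}$, let $u_i<0$ be the mollification of $u$ at scale $\delta$ in the chart $z_i$, and put
\[
v_i=-\log(-u_i).
\]

\emph{Step 1: comparison with suprema.}
Let $|z_i(x)|\leq2$ and $0<r\leq1$.
Denote by $B_i(x,r)$ the closed ball of center $x$ and radius $r$ in the chart $z_i$, and by $b_i(r)=b_i(x,r)$ the maximum of $u$ on it.
This is a negative, non-decreasing, convex function of $\log r$.
Since $b_i(1)<0$, convexity gives
\begin{equation}\label{eq:convex}
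0\leq b_i(a\delta)-b_i(\delta)\leq\frac{\log a}{|\log\delta|}\,|b_i(\delta)|\qquad(1\leq a\leq1/\delta).
\end{equation}
Choose $y\in B_i(x,\delta)$ with $u(y)=b_i(\delta)$.
We have $B_i(x,\delta)\subset B_i(y,2\delta)\subset B_i(x,3\delta)$, and $b_i(3\delta)-u$ is non-negative and superharmonic on the last ball.
So its mean over $B_i(x,\delta)$ is at most $4^n(b_i(3\delta)-b_i(\delta))$.
By (\ref{eq:convex}), the mean of $b_i(\delta)-u\geq0$ over $B_i(x,\delta)$ is therefore at most $C|b_i(\delta)|/|\log\delta|$.
Consequently
\begin{equation}\label{eq:harnack}
|b_i(\delta)|\leq|u_i(x)|\leq\Bigl(1+\frac{C}{|\log\delta|}\Bigr)|b_i(\delta)|,
\end{equation}
and the mean of $|u|$ over $B_i(x,\delta)$ is at most $C|u_i(x)|$.

\emph{Step 2: properties of the $v_i$.}
For sufficiently small $\delta$, the following hold.
\begin{itemize}
\item[(a)] $dd^cv_i\geq\frac{\ve}{2}\omega$.
\item[(b)] $|v_i-v_j|\leq C/|\log\delta|$ where both functions are defined.
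\item[(c)] For fixed $\delta$, the derivatives of $v_i$ of each positive order are bounded uniformly in $i$.
\item[(d)] For fixed $\delta$, we have $v_i(x)\to+\infty$ as $x$ tends to infinity in $X$, uniformly in the indices $i$ with $|z_i(x)|\leq2$.
\end{itemize}
Indeed, the coefficients of $\omega$ are uniformly Lipschitz, so mollifying the inequality in $(iii)$ gives $dd^cu_i\geq\ve(1-C\delta)|u_i|\,\omega$.
As $dd^cv_i\geq dd^cu_i/|u_i|$, we get (a).
If $\lambda^2\delta<1$, then $B_j(x,\delta)\subset B_i(x,\lambda^2\delta)$.
By (\ref{eq:convex}) it follows that $|b_j(\delta)|\geq(1-C/|\log\delta|)\,|b_i(\delta)|$, and the same holds with $i$ and $j$ exchanged.
Together with (\ref{eq:harnack}) this gives (b).
A derivative of $u_i$ of order $k$ at $x$ is bounded by a constant depending on $k$ and $\delta$ times the mean of $|u|$ over $B_i(x,\delta)$.
By Step 1 it is thus bounded by such a constant times $|u_i(x)|$, which gives (c).
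Finally, $|u_i(x)|$ is bounded by a constant depending on $\delta$ times the $L^{n+1}$ norm of $u$ on $B_i(x,\delta)$.
This norm tends to $0$ at infinity because $u\in L^{n+1}(X,\omega^n)$, which gives (d).

\emph{Step 3: gluing.}
Fix $\eta>0$ such that $\eta\,dd^c|z_i|^2\leq\frac{\ve}{4}\omega$ for all $i$.
Then fix $\delta$ so small that (a)--(d) hold and the bound in (b) is at most $\eta$.
Put $w_i=v_i-\eta|z_i|^2$, so that $dd^cw_i\geq\frac{\ve}{4}\omega$.
If $3\leq|z_i(x)|^2\leq4$, choose $j$ with $|z_j(x)|<1$. Then
\begin{equation}\label{eq:drop}
w_i(x)\leq v_i(x)-3\eta\leq v_j(x)-2\eta\leq w_j(x)-\eta .
\end{equation}

Let ${\rm Max}$ be the regularized maximum with parameter $\eta/2$ \cite[Chapter I, (5.18)]{DeB}.
It is smooth, convex, and non-decreasing in each argument, it dominates the maximum, and it commutes with the addition of a common constant.
An argument that is smaller than another one by at least $\eta$ can be omitted.
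Define
\[
w(x)={\rm Max}\,\{w_i(x)\mid|z_i(x)|<2\}.
\]
By (\ref{eq:drop}), $w$ is locally the regularized maximum of a fixed finite family of the $w_i$, and so it is smooth.
The first derivatives of ${\rm Max}$ are non-negative with sum $1$.
Together with convexity, this gives $dd^cw\geq\frac{\ve}{4}\omega$.
The number of arguments is bounded, and ${\rm Max}$ is a mollification of a Lipschitz function.
Hence (c) shows that the derivatives of $w$ of each positive order are bounded.
By (d), $w$ is an exhaustion function.
Thus $v=4w/\ve$ satisfies $(iv)$.
\end{proof}

It remains to prove the last assertion of the theorem.
By $(iv)$ and Grauert's solution of the Levi problem \cite{Gra}, $X$ is Stein.
Add a constant to $v$ so that $v\geq0$, and choose $c>0$ with $c\,dv\wedge d^cv\leq\frac12\omega$.
Then $-e^{-cv}\colon X\to[-1,0)$ is proper, and
\[
dd^c(-e^{-cv})=c\,e^{-cv}(dd^cv-c\,dv\wedge d^cv)>0 .
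\]
Hence $X$ is hyperconvex. \qed

\subsection{Proofs of Theorems \ref{thm:main} and \ref{thm:hyp}}
Let $M$ and $H$ be as in Theorem \ref{thm:main}; the group $H$ may be trivial.
The covering $X=\wM/H$ has bounded geometry.
By Lemma \ref{lem:primitives} $(ii)$, its K\"ahler form has a bounded measurable primitive.
In particular this form is exact, so $X$ is non-compact.
Theorem \ref{thm:general} now gives Theorem \ref{thm:main}.

Under the assumptions of Theorem \ref{thm:hyp}, $M$ is K\"ahler hyperbolic by Lemma \ref{lem:primitives} $(i)$, so Theorem \ref{thm:main} applies.
A closed manifold of negative sectional curvature is aspherical and has word hyperbolic fundamental group, which gives the last assertion. \qed

\subsection{Proof of Theorem \ref{thm:functions}}
Let $v$ be as in Theorem \ref{thm:general} $(iv)$.
Fix a smooth function $\theta\geq0$ on $\mathbb{C}^n$, supported in the unit ball and equal to $1$ near $0$.
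For $x\in X$ put $\psi_x=(n+1)\,\theta(z_x)\log|z_x|^2\leq0$, extended by zero.
The forms $dd^c\psi_x$ and the Ricci form are bounded below by a uniform multiple of $-\omega$.
Hence there is $b>0$ such that, for all $x\neq y$, the weight $\Phi=bv+\psi_x+\psi_y$ satisfies $dd^c\Phi+{\rm Ric}(\omega)\geq\omega$.

Let $g$ be a smooth function with compact support that is holomorphic near $x$ and $y$ and has the prescribed $1$-jets there.
By H\"ormander's estimate on the Stein manifold $X$ (see \cite[Chapter VIII, \S6]{DeB}), there is $h$ with $\delbar h=\delbar g$ and $\int_X|h|^2e^{-\Phi}\omega^n<\infty$.
The poles of $\Phi$ force $h$ to vanish to order at least two at $x$ and $y$.
So $f=g-h$ is holomorphic, has the prescribed jets, and satisfies $\int_X|f|^2e^{-bv}\omega^n<\infty$.
As $v$ is Lipschitz, the mean value inequality in the charts $z_i$ shows that $e^{-bv/2}f$ is bounded.
We may take $a=\frac{b}{2}\sup|dv|$. \qed

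\section{Examples and discussions}

\subsection{Examples}
Let $X$ be the unit ball of $\mathbb{C}^n$ with $\omega=dd^cv$, where $v=-\log(1-|z|^2)$.
Here $dv\wedge d^cv\leq\omega$, and $\omega^n$ is a constant multiple of $(1-|z|^2)^{-n-1}$ times the Euclidean volume form.
For $\frac{n}{n+1}<a<1$, the function $u=-(1-|z|^2)^a$ satisfies condition $(iii)$ of Theorem \ref{thm:general} with $\ve=a(1-a)$.
On the other hand, any negative plurisubharmonic function on the ball is bounded above near the boundary by $c\log|z|$ for some $c>0$, and so it is not in $L^n(X,\omega^n)$.
Thus the exponent $n+1$ cannot be replaced by $n$.

Bounded geometry cannot be replaced by completeness.
On the punctured unit ball, put $v=-\log(-\log|z|^2)$ and $\omega=dd^cv$.
Then $\omega$ is a K\"ahler form and $dv\wedge d^cv\leq\omega$.
Since $v$ is a proper map to $\mathbb{R}$, the metric is complete, and $d^cv$ is a bounded primitive of $\omega$.
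For $n\geq2$ this manifold is not Stein.

\subsection{The boundedness assumption and the question of Shafarevich}
The conditions of Theorem \ref{thm:general} are not necessary for $X$ to be Stein.
The flat space $\mathbb{C}^n$ has a primitive of linear growth, but it has no non-constant negative plurisubharmonic function.
So the method does not apply as it stands to unbounded primitives, and the conjecture of \cite{LMW} for arbitrary fundamental groups is not settled here.
We also make no claim about bounded holomorphic functions.

In the other direction, Theorem \ref{thm:general} restricts all counterexamples, including the one in \cite{OAI}.
If an infinite covering $X$ of a compact K\"ahler manifold is not Stein, then condition $(ii)$ fails.
Hence $X$ carries smooth closed positive forms $S_j$ and functions $\chi_j\in C_c^\infty(X)$ such that
\[
\int_X\chi_j^2\,\omega\wedge S_j=1,\qquad\int_Xd\chi_j\wedge d^c\chi_j\wedge S_j\longrightarrow0 .
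\]
By Lemma \ref{lem:linalg} $(i)$, the compactly supported positive forms $\chi_j^2S_j$ then have unit mass, while the masses of their differentials tend to $0$.

\subsection{Applications}
Condition $(i)$ of Theorem \ref{thm:general} does not require $d\alpha$ to be of type $(1,1)$.
This makes it stable under deformations, even those along which the given K\"ahler class does not remain of type $(1,1)$.

\begin{corollary}
Every sufficiently small deformation of a connected compact K\"ahler hyperbolic manifold has Stein and hyperconvex universal covering.
\end{corollary}

\begin{proof}
Regard the deformation as a family of complex structures $J_s$ on $M$.
Let $\omega_0$ be a K\"ahler form for $J_0$ whose lift has a bounded primitive $\alpha$.
For small $s$, the manifold $(M,J_s)$ is K\"ahler by the stability theorem of Kodaira and Spencer, and the $(1,1)$-part of $\omega_0$ with respect to $J_s$ is positive definite.
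By the compactness of $M$, a multiple of $\alpha$ satisfies condition $(i)$ of Theorem \ref{thm:general} on $(\wM,J_s)$.
\end{proof}

The last application is purely topological.

\begin{corollary}
Let $M$ be a connected compact K\"ahler hyperbolic manifold of dimension $n\geq3$.
Then $\wM$ is simply connected at infinity.
In particular, the universal covering of an aspherical compact K\"ahler manifold of dimension $n\geq3$ with word hyperbolic fundamental group is diffeomorphic to $\mathbb{R}^{2n}$.
\end{corollary}

\begin{proof}
By Theorem \ref{thm:main}, $\wM$ has a strictly plurisubharmonic Morse exhaustion function $v$.
Its critical points have index at most $n$.
For a regular value $c$, the space $\wM$ is therefore obtained from $\{v\geq c\}$, up to homotopy, by attaching cells of dimension at least $n\geq3$.
Hence $\{v\geq c\}$ is connected and simply connected, which is the first assertion.
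The second follows from Lemma \ref{lem:primitives} $(i)$ and Stallings' theorem \cite{St}, by which a contractible manifold of real dimension at least five that is simply connected at infinity is diffeomorphic to Euclidean space.
\end{proof}

\end{document}
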